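\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage[ruled, vlined, linesnumbered]{algorithm2e}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\T}{\mathcal{T}}
\newcommand{\nos}[2]{\mathrm{nos}_{#1}^{#2}}
\newcommand{\alarm}[2]{\mathrm{alarm}_{#1}^{#2}}
\newcommand{\zone}{\mathrm{zone}}
\newcommand{\gate}{\mathrm{gate}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}

\title{An $O(\log^2 D)$-competitive algorithm for the Multilevel Aggregation Problem with Deadlines or Delay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online multi-level aggregation, in which requests arrive at the nodes of a weighted rooted tree and are served by transmitting subtrees that contain the root. For trees of depth $D$, the best known competitive ratios are $D$ when requests have deadlines \cite{McM,Dual} and $2D$ when they accrue delay costs \cite{Dual}.

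We give deterministic $O(\log^2 D)$-competitive algorithms for both versions. The delay result follows from a reduction showing that, on every tree, the competitive ratios of the two versions are within a constant factor of each other. The depth can be replaced by the caterpillar dimension, so we also obtain the ratio $O((\log\log n)^2)$ on every tree with $n$ nodes, where the previous bound was $O(\log n)$.
\end{abstract}

\section{Introduction}

A supplier that ships goods through a hierarchy of depots pays for each leg of a route once, however many orders travel along it. When an urgent order forces a shipment, it is tempting to send other orders with it. Doing so may save a later trip. It may also be a waste, because a new order for the same destination could arrive a moment later.

The \textit{multi-level aggregation problem} of Bienkowski et al.\ \cite{OG} models this decision. Requests appear over time at the nodes of a weighted rooted tree. A service pays for a subtree containing the root and satisfies every request waiting in that subtree. In the deadline version (MLAPD), each request must be satisfied within a given time window. In the delay version (MLAP), requests incur costs while they wait. Trees of depth one and two give TCP acknowledgment and joint replenishment. For deeper trees, the main question is how the competitive ratio depends on the depth $D$. The known lower bounds are constants, while the upper bound for deadlines has been linear in $D$ since 2017 \cite{BFNT}.

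\subsection{Our Contributions}

Let $k=\lfloor \log_2 D\rfloor+1$. Our main result is a deterministic polynomial-time algorithm for MLAPD with competitive ratio
\[
12k(k+1)+2=O(\log^2 D)
\]
(Theorem~\ref{thm:main}). This improves on the ratio $D$ of McMahan \cite{McM}, and to our knowledge it is the first bound that is sublinear in the depth. We have not optimized the constants. The ratio is below $D$ for every $D\ge 1587$, and the earlier algorithms remain preferable on shallow trees.

The linear bounds arise because all ancestors of a node may invest in it, while the optimal schedule pays for it once. We route these investments through \emph{gates} placed according to the binary expansions of the levels. At most $k$ gates are responsible for any node, and an investment passes through at most $k$ gates.

We also show that an $\alpha$-competitive algorithm for MLAPD on a tree gives a $(4\alpha+1)$-competitive algorithm for MLAP on the same tree (Theorem~\ref{thm:delay}). McMahan \cite{McM} asked how the two versions compare, and this answers the question up to a constant factor. It also lowers the ratio for MLAP from $2D$ to $O(\log^2 D)$.

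Finally, both bounds hold with the caterpillar dimension $H$ in place of $D$, at the loss of a factor $4$ (Theorem~\ref{thm:cat}). Since $H\le 1+\log_2 n$, both problems admit $O((\log\log n)^2)$-competitive algorithms on trees with $n$ nodes.

\subsection{Related Work}

The first competitive algorithms for arbitrary depth had ratios exponential in $D$ \cite{OG}. For MLAPD, Buchbinder et al.\ \cite{BFNT} obtained $6(D+1)$ and McMahan \cite{McM} obtained $D$. For MLAP, Azar and Touitou \cite{AT19} obtained $O(D^2)$. Recently, Ahmadian et al.\ \cite{Dual} used dual fitting to prove the ratios $D$ for MLAPD and $2D$ for MLAP. In terms of other parameters, Azar and Touitou \cite{AT20} obtained $O(\log n)$ for both versions, and Lin and Turoczy \cite{LT} obtained $e(4H+2)$ for MLAPD.

For $D=2$, the optimal deterministic ratio is $2$ with deadlines, and it lies between $2.754$ and $3$ with delay \cite{JRP,OPD}. On paths of unbounded length, the optimal ratio with deadlines is $4$ \cite{OG}. No lower bound that grows without limit in $D$ is known. Offline, MLAPD has a $2$-approximation \cite{Sensor,OG}, and we use the argument behind it in Lemma~\ref{lem:offline}.

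We borrow several ideas. Giving a node a budget to spend on its subtree in deadline order is standard \cite{BFNT,AT19,McM}. Our use of lateness and phases follows \cite{OG,McM}. The closest algorithm to ours is that of Lin and Turoczy \cite{LT}, in which a node invests a large multiple of its cost and then sets a timer to the earliest deadline left in its subtree. Our alarms are a variant of their timers. Our fees resemble their repurchase of earlier investments, and our factor $(1+1/k)^k$ corresponds to their $(1+1/D)^D$. The intervals of levels that we use are those of a Fenwick tree \cite{Fen}. In the delay reduction, letting delay accumulate against node costs is familiar from TCP acknowledgment \cite{TCP} and from primal-dual algorithms for inventory problems \cite{LRS,OPD}.

\section{Preliminaries}

\paragraph{Deadlines.} The tree $\T$ has root $r$ and positive node costs $c(v)$, and is known in advance. We write $c(S)=\sum_{v\in S}c(v)$. The level $L_v$ is the number of nodes on the path from $r$ to $v$, the depth $D$ is the largest level, and $\T_v$ is the subtree rooted at $v$. A request $\rho=(v,a_\rho,d_\rho)$ is revealed at time $a_\rho$ and has the window $[a_\rho,d_\rho]$. We let $P_\rho$ be the path from $r$ to its node, and we say that $\rho$ is in $\T_u$ if its node is.

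A service $(S,t)$ transmits a subtree $S\ni r$ at time $t$ and costs $c(S)$. It satisfies the \emph{pending} requests at nodes of $S$, meaning those that have arrived and are not yet satisfied. Every request must be satisfied within its window. There are finitely many requests, and deadlines may coincide. Requests arriving at time $t$ are revealed before the service at time $t$ is chosen. We write ALG and OPT for the online schedule and a fixed optimal schedule, and also for their costs. An algorithm is $\alpha$-competitive if $\ALG\le\alpha\cdot\OPT$ on every input.

\paragraph{Delay.} In MLAP, a request has a delay function $g_\rho$ on $[a_\rho,\infty)$ instead of a deadline, and satisfying it at time $t$ adds $g_\rho(t)$ to the cost. The function is revealed on arrival. As usual, it is continuous, nondecreasing and unbounded, with $g_\rho(a_\rho)=0$.

\paragraph{Phases.} For an instance of MLAPD, let $\nos{v}{t}$ be the first time strictly after $t$ at which OPT transmits $v$, or $\infty$ if there is none. Since services are rooted subtrees and OPT is feasible, we have the following.
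\begin{itemize}
\item[(F1)] If $w\in\T_v$, then $\nos{w}{t}\ge\nos{v}{t}$.
\item[(F2)] A request in $\T_v$ that arrives after time $t$ has deadline at least $\nos{v}{t}$.
\end{itemize}
A \emph{$v$-phase} is a maximal interval of times $t$ on which $\nos{v}{t}$ is constant. If $t\le t'<\nos{v}{t}$, then $t$ and $t'$ are in the same $v$-phase.

\section{Special Tree Classes}

We begin by showing that long paths do not matter, so that every bound in terms of depth improves on trees with little branching. Partition $\T$ into downward paths, each ending at a leaf. The \emph{caterpillar dimension} $H$ is the smallest number for which some such partition has every root-to-leaf path meeting at most $H$ parts. Clearly $H\le D$. Continuing each path into a child with the largest subtree shows that $H\le 1+\log_2 n$ \cite{ST}. The parameter was first used for MLAPD in \cite{LT}. We apply to each part the standard rounding of distances to powers of two.

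\begin{theorem}\label{thm:cat}
If MLAPD has an $\alpha$-competitive algorithm on every tree of depth at most $H$, then it has a $4\alpha$-competitive algorithm on every tree of caterpillar dimension at most $H$.
\end{theorem}

\begin{proof}
Fix a partition attaining $H$. For a node $v$ in a part $Q$, let $\ell(v)$ be the cost of the prefix of $Q$ ending at $v$, and let $f(v)=(Q,\lceil\log_2\ell(v)\rceil)$. Form a forest on the values of $f$. The node $(Q,i)$ has cost $2^i$. It is a root if $r\in Q$, and otherwise its parent is $f(u)$, where $u$ is the parent of the top node of $Q$. The forest has depth at most $H$. Move each request from $v$ to $f(v)$, and run the given algorithm on each tree of the forest.

When the algorithm transmits $S'$, we transmit the union, over $(Q,i)\in S'$, of the prefixes $\{v\in Q:\ell(v)\le 2^i\}$. This is a rooted subtree of $\T$ that costs no more than $S'$ and contains every $v$ with $f(v)\in S'$. So our schedule is feasible.

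Conversely, if $S$ is a service in $\T$, then $f(S)$ is closed under taking parents. If $S\cap Q$ has cost $\ell>0$, its image consists of nodes whose costs are distinct powers of two smaller than $2\ell$, so it costs less than $4\ell$. Hence the optimum for the forest is at most $4\cdot\OPT$.
\end{proof}

\section{Arbitrary Trees}

This section presents our algorithm for MLAPD, which we call \textsc{Sluice}. Set
\[
k=\lfloor\log_2 D\rfloor+1,\qquad K=6k(k+1).
\]

\paragraph{Intuition.} From time to time a node $u$ \emph{fires}, and spends $Kc(u)$ on the most urgent requests in $\T_u$. It cannot fire again until the earliest deadline left in $\T_u$, or that of a newer request, has been reached. We then say that its alarm rings. If OPT has not transmitted $u$ in the meantime, the money was spent on nodes whose own alarms were about to ring. Suppose that each ring of a node $x$ absorbs at most $Kc(x)/2$ of such money. Then at least half of all rings, by cost, can be charged to OPT.

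The difficulty is that $D$ different ancestors may pay for $x$ before its alarm rings. We therefore let $x$ be bought only through one of at most $k$ gates. A gate that needs $x$ repeatedly charges $(k+1)c(x)$ for it, and spends the extra $kc(x)$ on requests further ahead. In this way all but a $1/(k+1)$ fraction of the fee moves on. Money passes through at most $k$ gates, so a constant fraction of it survives. Only the last fee of a phase can be wasted, and this costs $O(k)\cdot c(x)$ at each of the $k$ gates.

\paragraph{Alarms.} Let $s$ be the last time before $t$ at which $v$ fired, with $s=-\infty$ if there is none. Consider the requests in $\T_v$ that have arrived by time $t$ and that ALG did not satisfy at or before time $s$. We let $\alarm{v}{t}$ be their smallest deadline, or $\infty$ if there are none. Requests satisfied after time $s$ still count. The node $v$ is \emph{ripe} at time $t$ if $\alarm{v}{t}\le t$. Every request in $\T_v$ that is pending at time $t$ has deadline at least $\alarm{v}{t}$. In particular, all nodes on the path to a due request are ripe.

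\paragraph{Zones and gates.} Let $\rank(w)$ be the largest $j$ such that $2^j$ divides $L_w$, and let
\[
\zone(w)=\{x\in\T_w: L_x<L_w+2^{\rank(w)}\}.
\]
For $x\in\T_u$, define $\gate(u,x)=u$ if $x\in\zone(u)$. Otherwise define $\gate(u,x)=\gate(u',x)$, where $u'$ is the node of level $L_u+2^{\rank(u)}$ on the path from $u$ to $x$. We use three properties.
\begin{itemize}
\item[(Z1)] Ranks lie in $\{0,\dots,k-1\}$.
\item[(Z2)] Zones of distinct nodes of equal rank are disjoint, so each node lies in at most $k$ zones. Indeed, if $x\in\zone(w)$ and $\rank(w)=j$, then $L_w=2^j\lfloor L_x/2^j\rfloor$.
\item[(Z3)] If $w=\gate(u,x)$, then $w\in\T_u$ and $x\in\zone(w)$, and either $w=u$ or $\rank(w)>\rank(u)$. Indeed, $L_u+2^{\rank(u)}$ is divisible by $2^{\rank(u)+1}$.
\end{itemize}

\paragraph{Sweeps.} Each node $w$ has a balance $B(w)$, initially $0$, which is kept from one service to the next. While a service $S$ is being built, each node also has a price and is either open or closed. A pending request is \emph{uncovered} if its node is not currently in $S$. Algorithm~\ref{alg:sluice} builds the service using the procedure in Algorithm~\ref{alg:sweep}.

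\begin{algorithm}[ht]
\caption{\textsc{Sluice}}\label{alg:sluice}
\KwData{Some pending request has its deadline at the current time $t$}
$S\gets$ the union of the paths $P_\rho$ over all pending $\rho$ with $d_\rho=t$\;
close every node\;
set $p(x)\gets 0$ for ripe nodes $x$, and $p(x)\gets c(x)$ for all others\;
\While{$S$ contains a ripe node $u$ that has not fired at time $t$}{
  $u$ fires: \textsc{Sweep}$(u,Kc(u))$\;
}
\textbf{transmit} $S$\;
\end{algorithm}

\begin{algorithm}[ht]
\caption{\textsc{Sweep}$(u,b)$}\label{alg:sweep}
\While{$b>0$ and $\T_u$ has an uncovered request}{
  $\rho\gets$ an uncovered request in $\T_u$ with the earliest deadline\;
  $x\gets$ the highest node of $P_\rho\setminus S$;\quad $w\gets\gate(u,x)$\;
  \uIf{$p(x)=0$}{
    $S\gets S\cup\{x\}$\;
  }
  \uElseIf{$w$ is open}{
    \emph{purchase:} subtract $\min\{b,p(x)\}$ from both $b$ and $p(x)$\;
  }
  \Else{
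    $Z\gets\{z\in\zone(w): t<\alarm{z}{t}\le d_\rho\}$;\quad $\mathit{fee}\gets(k+1)c(Z)$\;
    \emph{deposit:} move $\min\{b,\max\{0,\mathit{fee}-B(w)\}\}$ from $b$ to $B(w)$\;
    \If{$B(w)\ge\mathit{fee}$}{
      $B(w)\gets B(w)-\mathit{fee}$\;
      open $w$, and set $p(z)\gets 0$ for all $z\in Z$\;
      \textsc{Sweep}$(w,kc(Z))$\;
    }
  }
}
\end{algorithm}

A sweep called by Algorithm~\ref{alg:sluice} is a \emph{firing sweep}. A sweep called when a node opens is a \emph{gate sweep}. Each sweep has its own budget $b$, and any unspent part is discarded. The \emph{payments} of a sweep are the purchases and deposits made from its own budget.

Whenever \textsc{Sweep}$(u,\cdot)$ is called, all proper ancestors of $u$ are in $S$. So $x\in\T_u$, and $S$ remains a rooted subtree. Each iteration adds a node to $S$, brings a price to zero, opens a node, or exhausts a budget. In one service, each node fires at most once and opens at most once. Hence a service is built in $O(n)$ iterations. The schedule is feasible because of the first line of Algorithm~\ref{alg:sluice}.

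\begin{theorem}\label{thm:main}
\textsc{Sluice} is $(12k(k+1)+2)$-competitive for MLAPD on trees of depth $D$, where $k=\lfloor\log_2D\rfloor+1$.
\end{theorem}

We compare both ALG and OPT with the total cost of the rings, which we now define.

\subsection{ALG's Structure}

\paragraph{Rings.} Let $s_1<\dots<s_m$ be the times at which $v$ fires, and put $s_0=-\infty$ and $s_{m+1}=\infty$. During the period $(s_i,s_{i+1}]$, the alarm of $v$ can only decrease. Let $e_i$ be its final value in that period. If $e_i$ is finite, we call it a \emph{ring} of $v$.

We have $e_i>s_i$, since a request that ALG has not satisfied by time $s_i$ has a later deadline. For $i<m$ we have $e_i\le s_{i+1}$, since only ripe nodes fire. Thus the rings lie in distinct periods, and their number $N_v$ is at least $m$. Define
\[
\Phi=\sum_{v\in\T}c(v)N_v .
\]

\begin{lemma}\label{lem:alg}
$\ALG\le(K+1)\Phi$.
\end{lemma}

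\begin{proof}
Every ripe node of a service fires, so these nodes cost at most $\Phi$ in total. Every other node of a service had its price reduced from its cost to zero, by purchases or by an opening. So these nodes cost at most $X+Y$, where $X$ is the total of all purchases and $Y$ is the sum of $c(Z)$ over all openings.

Balances are never negative, so the deposits total at least $(k+1)Y$. Firing sweeps receive at most $K\Phi$ and gate sweeps receive $kY$. Therefore $X+(k+1)Y\le K\Phi+kY$, which gives $X+Y\le K\Phi$.
\end{proof}

\begin{lemma}\label{lem:ring}
If $x\in\T_w$ and $t<\alarm{x}{t}<\nos{w}{t}$, then $\alarm{x}{t}$ is a ring of $x$, and it lies in the same $w$-phase as $t$.
\end{lemma}

\begin{proof}
By (F2), requests in $\T_x$ that arrive after time $t$ have deadlines at least $\nos{w}{t}$, so they do not lower the alarm. Hence $\alarm{x}{t}$ is the final value of the alarm in the period containing $t$. The second claim follows from the definition of a phase.
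\end{proof}

\paragraph{Late payments.} Consider a payment made at time $t$, in an iteration with request $\rho$ and gate $w$. It is \emph{late} if $d_\rho<\nos{w}{t}$. Note that $\rho$ is in $\T_w$ and that $\T_w\subseteq\T_u$. So $\rho$ has the earliest deadline among the uncovered requests in $\T_w$ at that moment.

A sweep of $u$ at time $t$ is \emph{useful} if, when it ends, $\T_u$ has an uncovered request with deadline smaller than $\nos{u}{t}$. That request was uncovered throughout the sweep. So a useful sweep spends its whole budget, and by (F1) all its payments are late. The next two lemmas bound the late payments.

\begin{lemma}\label{lem:purchase}
The late purchases total at most $k\Phi$.
\end{lemma}

\begin{proof}
Consider a late purchase at time $t$, with request $\rho$, node $x$ and gate $w$. The price of $x$ is positive, so $x$ is not ripe. Since $\rho$ is pending in $\T_x$, we have
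\[
t<\alarm{x}{t}\le d_\rho<\nos{w}{t}.
\]
By Lemma~\ref{lem:ring}, $e=\alarm{x}{t}$ is a ring of $x$. Assign the purchase to the triple $(w,x,e)$.

Suppose that a purchase at a later time $t'>t$ is assigned to the same triple, so that $t'<\alarm{x}{t'}=e$. Every request in $\T_w$ that is pending at time $t'$ has deadline at least $e$. Indeed, if it arrived by time $t$, it was uncovered when $\rho$ was chosen, so its deadline is at least $d_\rho$. If it arrived later, (F2) applies. Now $w$ was opened at time $t'$ before the purchase, in an iteration whose request was pending in $\T_w$. The set $Z$ of that iteration therefore contained $x$, and $p(x)$ was set to zero. This contradicts the purchase at time $t'$.

So all purchases assigned to one triple occur in one service, and they total at most $c(x)$. By (Z2) and (Z3), there are at most $kN_x$ triples for each $x$.
\end{proof}

\begin{lemma}\label{lem:deposit}
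Let $G(w)$ be the total budget of the useful gate sweeps of $w$. The late deposits into $B(w)$ total at most
\[
\frac{k+1}{k}\,G(w)+(k+1)\sum_{z\in\zone(w)}c(z)N_z .
\]
\end{lemma}

\begin{proof}
Fix a $w$-phase that contains a positive late deposit into $B(w)$, and consider the last such deposit. Let $t$ be its time, and let $\rho$ and $Z$ be the request and the set of its iteration. Since the deposit is positive, $B(w)\le(k+1)c(Z)$ immediately after it. The balance was nonnegative when the phase began. So the deposits of the phase, up to and including this one, total at most $(k+1)c(Z)$ plus the fees withdrawn from $B(w)$ earlier in the phase.

Consider one of these earlier withdrawals, at time $s$. It opened $w$ for the rest of that service, and deposits are made only at closed nodes, so $s<t$. Since $d_\rho<\nos{w}{t}=\nos{w}{s}$, fact (F2) shows that $\rho$ arrived by time $s$. As $\rho$ is still pending at time $t$, it was uncovered when the gate sweep of $w$ at time $s$ ended. That sweep was therefore useful, and the fee was $(k+1)/k$ times its budget.

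Each $z\in Z$ satisfies $t<\alarm{z}{t}\le d_\rho<\nos{w}{t}$. By Lemma~\ref{lem:ring}, it has a ring in this $w$-phase. Hence a node $z\in\zone(w)$ belongs to $Z$ for at most $N_z$ phases. Summing over the phases proves the lemma.
\end{proof}

\subsection{Charging Scheme}

Let $I$ be the total budget of the useful firing sweeps. We follow this money through the ranks, and show that a constant fraction of it reaches the payments that we charged to rings above.

\begin{lemma}\label{lem:flow}
$I\le 3k(k+1)\Phi$.
\end{lemma}

\begin{proof}
For $0\le j<k$, let $A_j$ be the total amount that useful sweeps deposit at nodes of rank $j$, and let $G_j$ be the sum of $G(w)$ over these nodes. These deposits are late. Summing Lemma~\ref{lem:deposit} over the nodes of rank $j$, whose zones are disjoint, gives
\begin{equation}\label{eq:rank}
G_j\ge\frac{k}{k+1}A_j-k\Phi .
\end{equation}
For $0\le j\le k$, define
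\[
U_j=I+\sum_{i<j}(G_i-A_i).
\]
Then $U_0=I$. Useful sweeps spend their whole budgets, so $U_k$ is the total of the purchases that they make. Thus $U_k\le k\Phi$ by Lemma~\ref{lem:purchase}.

A node is open throughout its own gate sweep. By (Z3), that sweep deposits only at nodes of strictly larger rank. So deposits at ranks at most $j$ come from firing sweeps or from gate sweeps of rank smaller than $j$. This gives $\sum_{i\le j}A_i\le I+\sum_{i<j}G_i$, that is, $A_j\le U_j$. With \eqref{eq:rank}, we get
\[
U_{j+1}=U_j+G_j-A_j\ge U_j-\frac{A_j}{k+1}-k\Phi\ge\frac{k}{k+1}U_j-k\Phi .
\]
Applying this $k$ times, and using $(1+1/k)^k<3$, yields
\[
k\Phi\ge U_k\ge\Big(\frac{k}{k+1}\Big)^{k}I-k^2\Phi\ge\frac{I}{3}-k^2\Phi . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:opt}
$\Phi\le\OPT+I/K$.
\end{lemma}

\begin{proof}
Consider a ring $e_i$ of a node $v$. It is the deadline of a request $\rho$ in $\T_v$ that ALG did not satisfy by time $s_i$. If OPT transmits $v$ during $(s_i,e_i]$, charge the cost $c(v)$ of the ring to that occurrence of $v$. This always happens for $i=0$, because OPT satisfies $\rho$. The intervals $(s_i,e_i]$ are disjoint, so these charges total at most $\OPT$.

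Otherwise $i\ge1$ and $d_\rho=e_i<\nos{v}{s_i}$. By (F2), $\rho$ arrived by time $s_i$, so it was uncovered when the firing sweep of $v$ at time $s_i$ ended. That sweep was useful, and it contributes $Kc(v)$ to $I$. Distinct rings give distinct sweeps, so these rings cost at most $I/K$ in total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $K=6k(k+1)$, Lemmas~\ref{lem:flow} and~\ref{lem:opt} give $\Phi\le\OPT+\Phi/2$. Hence $\Phi\le2\cdot\OPT$. By Lemma~\ref{lem:alg}, $\ALG\le2(K+1)\cdot\OPT=(12k(k+1)+2)\cdot\OPT$.
\end{proof}

\section{Arbitrary Delays}

We now turn an instance of MLAP into an instance of MLAPD, online and on the same tree. In this section, OPT refers to the delay instance.

\paragraph{Intuition.} An auxiliary process decides how long each request can afford to wait. Its decisions depend on later arrivals, so we cannot assign a final deadline to a request when it arrives. Instead, we forecast the process at each arrival time, and issue a new deadline request whenever a forecast moves earlier. The process is designed so that the resulting windows remain cheap to satisfy.

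\paragraph{The filter.} The process, which we call the \emph{filter}, does not depend on the services of the algorithm. Each request $\rho$ enters $r$ on arrival and travels down $P_\rho$. It waits at a node until it \emph{passes} that node, and then immediately enters the next one. It \emph{matures} when it passes its own node, and we denote this time by $m_\rho$.

Each node $v$ has a bucket of capacity $c(v)$, initially empty. The delay that requests accrue while they wait at $v$ is poured into this bucket. The node $v$ \emph{flushes}, so that all requests waiting at $v$ pass it, as soon as one of the following holds.
\begin{enumerate}
\item[(i)] The bucket is full. It is then emptied, and we call this time a \emph{tick} of $v$.
\item[(ii)] Rule (i) does not apply, and some waiting request $\rho$ has $a_\rho\le s$, where $s$ is the most recent tick of $v$. The bucket is then left unchanged.
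\end{enumerate}
At any one time, arrivals are processed first, and then the nodes from the top down. Each flush passes at least one request. Every request matures, because delay functions are unbounded. Let $\nu_v$ be the number of ticks of $v$.

\paragraph{Forecasts.} For an arrival time $t$, run the filter to completion on just the requests that have arrived by time $t$. For such a request $\rho$ in $\T_v$, let $\tau_v^t(\rho)$ be the time at which it passes $v$ in this run. These values are known at time $t$. Let $\tau_v^{t-}(\rho)$ be the value forecast at the previous arrival time, with $\tau_v^{t-}(\rho)=\infty$ if $a_\rho=t$.

The reduction is as follows. At each arrival time $t$, for each request $\rho$ at a node $x$ with $\tau_x^t(\rho)<\tau_x^{t-}(\rho)$, issue the deadline request $(x,t,\tau_x^t(\rho))$. Give the issued requests to an algorithm for MLAPD, and transmit whatever it transmits.

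\begin{theorem}\label{thm:delay}
If the algorithm for MLAPD is $\alpha$-competitive on $\T$, then the resulting algorithm for MLAP is $(4\alpha+1)$-competitive on $\T$.
\end{theorem}

\subsection{The Filter's Structure}

\begin{lemma}\label{lem:pour}
$\sum_v c(v)\nu_v\le\sum_\rho g_\rho(m_\rho)\le\OPT$.
\end{lemma}

\begin{proof}
The middle sum is the total amount poured, which gives the first inequality. For the second, cut time at the ticks of $v$ into intervals $(s,s']$, the first and last being unbounded. At most $c(v)$ is poured into the bucket of $v$ during such an interval. By rule (ii), all of it comes from requests in $\T_v$ that arrived after time $s$.

If OPT transmits $v$ during $(s,s']$, charge the amount poured to that occurrence of $v$. Otherwise OPT leaves these requests waiting through time $s'$, so it pays the very delay that was poured. Each piece of delay goes into only one bucket, so no cost of OPT is charged twice.
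\end{proof}

The next lemma says that new arrivals change the forecasts at a node only by truncating them all at a common time.

\begin{lemma}\label{lem:truncate}
For each arrival time $t$, there are values $\theta_v\in[t,\infty]$, nondecreasing along every downward path, such that
\[
\tau_v^t(\rho)=\min\{\tau_v^{t-}(\rho),\theta_v\}
\]
for every request $\rho$ in $\T_v$ with $a_\rho\le t$. If $\theta_v$ is finite, it is the largest of these values $\tau_v^t(\rho)$.
\end{lemma}

\begin{proof}
We compare the old and new runs of the filter, by induction on $L_v$. Let $\theta$ be the value for the parent of $v$, or $\theta=t$ if $v=r$. Each request in $\T_v$ enters $v$ in the new run at the minimum of $\theta$ and its old entry time. Here the old entry time of a request arriving at time $t$ is $\infty$. If no entry time changes, the two runs agree at $v$, and we set $\theta_v=\infty$.

Otherwise, the runs agree at $v$ before time $\theta$. In the new run, some request enters $v$ at time $\theta$ and none enters later. So $v$ flushes exactly once at or after time $\theta$ in the new run. Let $\theta_v$ be the time of that flush.

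From time $\theta$ until either run flushes $v$, every request waiting at $v$ in the old run also waits there in the new run. The bucket is therefore at least as full in the new run, and the most recent tick is the same in both. If either rule applied in the old run, one of them would apply in the new run too. So the old run does not flush $v$ during $[\theta,\theta_v)$. Requests that pass $v$ before time $\theta$ do so at the same times in both runs. All others pass at time $\theta_v$ in the new run, and no earlier in the old run.
\end{proof}

In particular, a request issued at node $x$ at time $t$ has the window $[t,\theta_x]$, so the deadline instance is well defined.

\begin{lemma}\label{lem:hit}
For every node $v$, there is a set of at most $2\nu_v$ times that meets the window of every issued request in $\T_v$.
\end{lemma}

\begin{proof}
Let $[t,d]$ be the window of a request issued at $x\in\T_v$. In the notation of Lemma~\ref{lem:truncate}, we have $t\le\theta_v\le\theta_x=d$. So $\theta_v$ is finite, and it is the forecast time at which the last of the requests in $\T_v$ with $a_\rho\le t$ passes $v$. Let $\varphi(t)$ be the time at which the last of these requests passes $v$ in the run on the whole input. Later arrivals only truncate forecasts, and they do so at times after $t$. Hence
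\[
t\le\varphi(t)\le d,
\]
and $v$ flushes at time $\varphi(t)$.

Now let $[t_1,d_1],\dots,[t_q,d_q]$ be pairwise disjoint windows of issued requests in $\T_v$, in chronological order. The first flush of $v$ is a tick, so $v$ has a tick by time $d_1$.

For $i<q$, all requests in $\T_v$ that arrived by time $t_i$ have passed $v$ by time $\varphi(t_i)\le d_i<t_{i+1}$. So the requests that pass $v$ at time $\varphi(t_{i+1})$ all arrived after $t_i$. If this flush follows rule (i), it is itself a tick. If it follows rule (ii), the most recent tick is no earlier than the arrival of one of these requests. In both cases, $v$ has a tick in $(t_i,d_{i+1}]$.

The intervals $(t_2,d_3],(t_4,d_5],\dots$ are disjoint and lie after $d_1$. Thus $\nu_v\ge1+\lfloor(q-1)/2\rfloor\ge q/2$. Finally, the fewest points needed to meet a finite family of closed intervals equals the largest number of pairwise disjoint intervals in the family.
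\end{proof}

\subsection{Charging Scheme}

The following lemma is the argument behind the offline $2$-approximation \cite{Sensor,OG}. We include its short proof.

\begin{lemma}\label{lem:offline}
In an instance of MLAPD, suppose that for each node $v$ the set of times $M_v$ meets the window of every request in $\T_v$. Then some feasible schedule costs at most $2\sum_v c(v)|M_v|$.
\end{lemma}

\begin{proof}
We choose the set $S_v$ of times at which $v$ is transmitted from the top down, starting with $S_r=M_r$. Let $v$ have parent $u$. For each $s\in M_v$, put into $S_v$ the last time of $S_u$ at or before $s$ and the first time of $S_u$ at or after $s$, when they exist. Then $S_v\subseteq S_u$ and $|S_v|\le2|M_v|$. The window of a request in $\T_v$ contains some $s\in M_v$ and, by induction, a time of $S_u$. So it contains one of the times chosen for $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:delay}]
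Forecasts never increase, and the forecast at the last arrival time is exact. So for each request $\rho$, we issue a request at its node, no earlier than $a_\rho$, with deadline $m_\rho$. Hence $\rho$ is satisfied by time $m_\rho$, and our total delay is at most $\OPT$ by Lemma~\ref{lem:pour}.

By Lemmas~\ref{lem:hit}, \ref{lem:offline} and~\ref{lem:pour}, the optimum of the deadline instance is at most $4\sum_v c(v)\nu_v\le4\cdot\OPT$. Our services therefore cost at most $4\alpha\cdot\OPT$.
\end{proof}

Combining Theorems~\ref{thm:cat}, \ref{thm:main} and~\ref{thm:delay} gives the remaining bounds.

\begin{corollary}
MLAP has a deterministic $(48k(k+1)+9)$-competitive algorithm on trees of depth $D$, where $k=\lfloor\log_2D\rfloor+1$. Both MLAPD and MLAP have deterministic algorithms with ratio $O(\log^2(H+1))$ on trees of caterpillar dimension $H$, and hence with ratio $O((\log\log n)^2)$ on trees with $n$ nodes.
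\end{corollary}

\section{Conclusions}

The competitive ratio of multi-level aggregation is at most polylogarithmic in the depth, with deadlines or with delay. We do not settle whether it is bounded by a constant. By Theorem~\ref{thm:delay}, a constant ratio for deadlines would give one for delay, and an unbounded lower bound for delay would give one for deadlines.

A nearer goal is $O(\log D)$. In our analysis, one factor of $k$ is the number of zones containing a node, and the other is the surcharge needed for money to survive $k$ gates. They multiply because each gate above a node may waste one fee for the same ring. Coordinating the gates so that only a constant number of these fees are wasted would remove a factor of $k$.

\end{document}
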